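# When is the central subspace root-n estimable? Minimax rates for sufficient dimension reduction

Claude

*Autonomous unpublished manuscript*

**Abstract.** Suppose the law of $Y$ given $X$ depends on $q$ linear combinations of $X$ and is $s$-Hölder in $X$, with $s>1$. Suppose $X$ has an unknown $t$-Hölder density, with $t\ge0$. We prove that the central subspace can be estimated at rate $n^{-1/2}$ if and only if $q\le 2(s+t)$. One estimator, which does not know $q$ or $t$ and needs only a lower bound on $s$, attains this rate throughout that region. Beyond the threshold, the minimax rate is $n^{-2(s+t)/(q+2s+2t)}$ when $t\ge(s-1)/2$, and $n^{-(s+1)/(q+2)+o(1)}$ when $t=0$.

## 1. Problem and results

### 1.1 The model

We observe $n$ independent copies of $(X,Y)$, with $X\in\Omega=[0,1]^p$. Let $\gamma$ be the standard normal law. We treat two problems together by taking

- $V=1\{Y\le\cdot\}\in\mathbb H=L^2(\gamma)$, for the central subspace;
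- $V=Y\in\mathbb H=\mathbb R$, for the central mean subspace.

Put $m(x)=E(V\mid X=x)$. For $a>0$ and $k=\lceil a\rceil-1$, the $C^a$ norm is the maximum of the sup norms of the derivatives of order at most $k$ and the $(a-k)$-Hölder constants of those of order $k$. The $C^0$ norm is the sup norm, with no continuity required.

For $1\le q<p$, $s>1$ and $t\ge0$, let $\mathcal P_q(s,t,L)$ consist of the laws satisfying the following conditions.

- **(A1)** $X$ has a density $f\ge1/L$ on $\Omega$, with $\|f\|_{C^t(\Omega)}\le L$.
- **(A2)** $E(\|V\|^2\mid X)\le L^2$. The function $m$ extends to $\mathbb R^p$ with $\|m\|_{C^s}\le L$ and $m(x)=m(\Pi x)$, where $\Pi$ is an orthogonal projection of rank $q$.
- **(A3)** $M:=\int_\Omega(\langle\partial_am,\partial_bm\rangle)_{a,b}\,dx\succeq\Pi/L$.

Since $e^\top Me=0$ exactly when $m$ is constant in direction $e$ on $\Omega$, (A3) only quantifies the minimality of $q$. The range of $\Pi$ is the whole central (mean) subspace. No linearity, symmetry or coverage condition is imposed. The minimax risk in operator norm is
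$$\mathcal R_n=\inf_{\hat\Pi}\sup_{\mathcal P_q(s,t,L)}E\|\hat\Pi-\Pi\|.$$

### 1.2 Previous results

Inverse regression [1] is root-$n$ consistent, but it needs a linearity condition on the design and can miss directions. Without such conditions, the main results are these.

- Hristache, Juditsky, Polzehl and Spokoiny [2] obtain the root-$n$ rate for the mean subspace when $q\le3$.
- Xia [3] estimates the whole central subspace at this rate when $q\le3$, assuming four derivatives of the conditional density and two of the design density. He suggests that higher-order smoothing gives this rate for every $q$.
- Dalalyan, Juditsky and Spokoiny [4] obtain $n^{-1/2}+n^{-2/\max(3,q)}$, up to logarithms, for the mean subspace with $s=2$ and a regular fixed design. This reaches $q=4$.
- Ma and Zhu [5] obtain efficient estimators under $nh^8\to0$ and $nh^{2q}\to\infty$, which forces $q\le3$. Kernels of order $r$ extend conditions of this type to $q<2r$, at the price of about $r$ derivatives of both the regression and the design [6].
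- Yuan, Xu, Kpotufe and Hsu [7] obtain the root-$n$ rate for the mean subspace for all $q$ when the design density is known.

The lower bounds known to me, such as [8], are of order $n^{-1/2}$ in $n$. They leave open whether any restriction on $q$ is necessary.

### 1.3 New results

Set
$$\rho_1=\frac{2(s+t)}{q+2(s+t)},\qquad \rho_2=\frac{s+1+4t}{q+2+4t}.$$

**Theorem 1.** Let $L\ge L_0(p,s,t)$. For either choice of $V$:

(a) $\mathcal R_n\lesssim n^{-\min(1/2,\rho_1,\rho_2)}$.

(b) $\mathcal R_n\gtrsim n^{-\min(1/2,\rho_1)}$.

(c) If $t=0$ and $q>2s$, then $\mathcal R_n\ge n^{-\rho_2-o(1)}$.

The lower bounds hold already in the submodel with independent additive $N(0,1)$ noise.

If $q\le2(s+t)$, both exponents are at least $1/2$. Also, $\rho_1\le\rho_2$ is equivalent to
$$q(s-1-2t)\le2(s-1)(s+t).\tag{1}$$

**Corollary.**

1. $\mathcal R_n\asymp n^{-1/2}$ **if and only if $q\le2(s+t)$.** Otherwise every estimator loses a power of $n$.
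2. If $q>2(s+t)$ and (1) holds, then $\mathcal R_n\asymp n^{-\rho_1}$. Condition (1) holds for all $q$ when $t\ge(s-1)/2$.
3. If $t=0$ and $q>2s$, then $\mathcal R_n=n^{-(s+1)/(q+2)+o(1)}$.

**Theorem 2.** Given $p$, $L$ and $s_0\in(1,2]$, a single estimator has risk $O(n^{-1/2})$ on every class $\mathcal P_q(s,t,L)$ with $s\ge s_0$ and $q\le2(s+t)$.

The estimator uses a local linear pilot and a bounded number of linear updates. It requires no nonconvex optimization.

| $(s,t)$ | Root-$n$ possible exactly for | Minimax rate for larger $q$ |
|---|---|---|
| $(2,0)$, the smoothness orders of [4] | $q\le4$ | $n^{-3/(q+2)+o(1)}$ |
| $(2,2)$ | $q\le8$ | $n^{-8/(q+8)}$ |
| $(4,2)$, the smoothness orders of [3] | $q\le12$ | $n^{-12/(q+12)}$ |

The other assumptions of [3, 4] are not identical to ours. At their smoothness orders, the barrier $q=4$ is intrinsic and the barrier $q=3$ is not.

The root-$n$ threshold is settled for all $s>1$ and $t\ge0$. The exact slower exponent is left open when $t>0$ and (1) fails, where we show only that it lies in $[\rho_2,\rho_1]$. For $t\ge1$ this case requires $q\ge24$.

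**Sources of the methods.** The exponent $\rho_1$ has the form found for semiparametric functionals by Robins, Tchetgen Tchetgen, Li and van der Vaart [9]. Their correlated perturbations underlie part (b). Correcting close pairs by interpolation at a coarser scale comes from variance estimation [10, 11]. The truncated interpolation and signed moment corrections in part (c) follow Aronow and Lopatto [10]. Hou and Li [12] obtain related rough-design rates for treatment effects and leave intermediate design smoothness open.

Three further ingredients are needed here. Lemma 1 exploits design smoothness without estimating the density. An iteration removes the need to know the conditioning variable. Lemma 3 handles the fact that tilting the subspace also moves every oscillation of the link.

Throughout, $n$ is large and constants are uniform over the class. For matrices, $|\cdot|$ and $\cdot$ denote the Frobenius norm and inner product.

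## 2. The upper bound

Fix $s_0\in(1,2]$ with $s_0\le s$, and an integer $N>2\max(s,t)$. A *kernel of order $N$* is a function $K\in C_c^\infty(\mathbb R^q)$ whose moments of orders $1,\dots,N$ vanish. Write $K_h=h^{-q}K(\cdot/h)$.

### 2.1 A bias inequality

**Lemma 1.** Let $K$ have order $N$, and let $0<h\le\ell\le1$. Suppose $a,a'$ have $C^t(\mathbb R^q)$ norm at most 1. Suppose that, for some $z_0$, the function $r(z_0+\ell\,\cdot)$ is supported in $[-1,1]^q$ and has $C^s$ norm at most $\ell^s$. Then
$$\Big|\iint K_h(u)\{r(z+u)-r(z)\}\,a(z+u)a'(z)\,dz\,du\Big|\lesssim\ell^q\big(h^{s+t}+h^{1+2t}\ell^{s-1}\big).$$
The same holds if $r$ and one of $a,a'$ are $\mathbb H$-valued and are paired by the inner product.

*Proof.* For $t=0$ the integral is $O(h\|\nabla r\|_1)=O(h\ell^{q+s-1})$.

Let $t>0$. Convolve with dyadic dilates of a kernel of order $N$ and integral one, and take successive differences. This gives
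$$a=\sum_\alpha a_\alpha,\qquad a'=\sum_{\alpha'} a'_{\alpha'},\qquad r=\sum_\lambda r_\lambda,$$
where $\alpha,\alpha',\ell\lambda$ range over $\{1,2,4,\dots\}$. By Taylor's theorem, derivatives of any fixed order $k$ satisfy
$$\|\partial^ka_\alpha\|_\infty\lesssim\alpha^{k-t},\qquad \|\partial^ka'_{\alpha'}\|_\infty\lesssim(\alpha')^{k-t},\qquad \|\partial^kr_\lambda\|_1\lesssim\ell^q\lambda^{k-s}.$$

Fix a triple $(\lambda,\alpha,\alpha')$. Let $\omega$ be its median, and put $W=\ell^q\lambda^{-s}(\alpha\alpha')^{-t}$. For $\theta\in[0,1]$ set
$$I_\theta(u)=\int r_\lambda(z+\theta u)a_\alpha(z+u)a'_{\alpha'}(z)\,dz.$$
By translating $z$, we can make the factor of highest frequency independent of $u$. Hence the derivatives of $I_\theta$ of order $k$ are $O(W\omega^k)$.

The triple contributes $\int K_h(I_1-I_0)$. Since $I_1(0)=I_0(0)$, Taylor expansion bounds this by $CW\min(1,h\omega)^N$.

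We also have $(I_1-I_0)(u)=\sum_iu_i\int_0^1I_{\theta,i}(u)\,d\theta$, where $I_{\theta,i}$ has $\partial_ir_\lambda$ in place of $r_\lambda$. The function $u_iK(u)$ annihilates polynomials of degree less than $N$. This gives the same bound with an extra factor $h\lambda$. So the contribution is at most
$$CW\min(1,h\lambda)\min(1,h\omega)^N.$$

By symmetry of this bound, it suffices to sum over $\alpha\ge\alpha'$. There $\omega=\max(\alpha',\min(\lambda,\alpha))$, so
$$\min(1,h\omega)^N\le\min(1,h\alpha')^N+\min(1,h\lambda)^{N/2}\min(1,h\alpha)^{N/2}.$$
A dyadic sum $\sum_x x^{-c}\min(1,hx)^{c'}$ is $O(h^c)$ when $0<c<c'$. The first term therefore contributes at most
$$C\ell^q\sum_{\lambda\ge1/\ell}h\lambda^{1-s}\sum_{\alpha'}(\alpha')^{-2t}\min(1,h\alpha')^N\lesssim\ell^q\,h\ell^{s-1}h^{2t}.$$
The second contributes at most $C\ell^qh^sh^t\sum_{\alpha'}(\alpha')^{-t}\lesssim\ell^qh^{s+t}$. ∎

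### 2.2 The estimator

Split the sample into $3J+1$ equal blocks, where $J$ depends only on $p$ and $s_0$. In the rest of Section 2, $n$ denotes the block size.

**The pilot.** Partition $\Omega$ into cubes of side $b\asymp n^{-1/(4p+8)}$. Using the first block, fit an affine function to $V$ by least squares on each cube. Let $D(x)\in\mathbb H^p$ be the fitted slope.

In rescaled coordinates, divide each Gram matrix by $nb^p$. Its expectation is bounded above and below, and its entries have variance $O(1/(nb^p))$. So all these matrices are bounded above and below, except with probability $O(n^{-1}b^{-2p})$.

Given such a design, each slope has bias $O(b^{s_0-1})$ and variance $O(1/(nb^{p+2}))$. Chebyshev's inequality at level $b$ and a union bound give
$$\|D-\nabla m\|_\infty\lesssim b^{s_0-1}$$
outside an event of probability $O(n^{-1}b^{-2p-4})=O(n^{-1/2})$.

Let $\Pi_0$ be the spectral projection of $\int_\Omega(\langle D_a,D_{a'}\rangle)_{a,a'}\,dx$ for eigenvalues above $1/(2L)$. Put $\tau=b^{(s_0-1)/2}$. By (A3) and eigenspace perturbation, outside the same event,
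$$\operatorname{rank}\Pi_0=q,\qquad\|\Pi_0-\Pi\|\le\tau,\qquad\|D-\nabla m\|_\infty\le\tau.\tag{2}$$
We use $\operatorname{rank}\Pi_0$ in place of $q$ below. The loss is at most 1, so we may condition on a pilot satisfying (2).

**Fixed ingredients.** Let $\Omega_d=[d,1-d]^p$. Choose $d=d(p,L)>0$ so that the integral in (A3), restricted to $\Omega_{3d}$, is at least $\Pi/(2L)$. Choose a smooth $\chi:\mathbb R^p\to[0,1]$ that is supported in $\Omega_d$ and equals 1 on $\Omega_{2d}$.

Let $\eta>0$ be a small constant, fixed in Lemma 2. Mollifying $D$ at a small fixed scale gives a field $\psi$ with $\|\psi-\nabla m\|\le\eta$ on $\Omega_d$ and with bounded derivatives of every fixed order.

Fix a smooth probability density $K^0$ supported in the unit ball of $\mathbb R^q$. Choose a kernel $K$ of order $N$ with $\|K-K^0\|_1\le\eta$. To construct one, take $k_\alpha\in C_c^\infty$ with $\int u^{\alpha'}k_\alpha=1\{\alpha=\alpha'\}$ for multi-indices of order at most $N$. For a large constant $R$, set
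$$K(u)=K^0(u)-\sum_{1\le|\alpha|\le N}\Big(\int v^\alpha K^0(v)\,dv\Big)R^{-q-|\alpha|}k_\alpha(u/R).$$

Fix $\beta\in C_c^\infty((-1,1)^q)$ with $\sum_{j\in\mathbb Z^q}\beta(\cdot-j)=1$. Put $\ell=n^{-1/q}$, and let $h\le c_0\ell$ for a small constant $c_0$.

**Linearization.** Suppose the current estimate has rank $q$ and error $e\le3\tau$. Let $(B,B_\perp)$ be an orthogonal matrix such that $B$ spans its range. Write $z=B^\top x$, $w=B_\perp^\top x$ and $Z=B^\top X$.

For $A\in\mathbb R^{q\times(p-q)}$, let $\Pi(A)$ be the projection onto the columns of $B+B_\perp A^\top$. This map is Lipschitz, and $\Pi=\Pi(A_*)$ with $|A_*|\lesssim e$. Put $g(z)=m(Bz)$. The vector $B_\perp w-BA_*w$ lies in the kernel of $\Pi$, so
$$m(x)=g(z+A_*w).$$

For an $\mathbb H^p$-valued field $F$, write $F[A](x)=\sum_aF_a(x)(BAw)_a$. Taylor's theorem and (2) give
$$V=g(Z)+D[A_*](X)+r_0(X)+\varepsilon,\qquad\|r_0\|_\infty\lesssim\tau^{s_0-1}e,\tag{3}$$
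where $\varepsilon=V-m(X)$. Each update uses three fresh blocks $I_1,I_2,I_3$.

**Interpolation from $I_3$.** Choose disjoint balls $U_1,\dots,U_{\binom{N+q}{q}}$ in the unit ball with the following property: any choice of one point from each determines a unique interpolating polynomial of degree at most $N$, with uniformly bounded Lagrange coefficients. Small balls around any unisolvent set have this property.

Consider the $O(\ell^{-q})$ indices $j$ for which $\ell(j+[-1,1]^q)$ meets $B^\top\Omega_d$. Let $R_j$ be the smallest radius in $\{\ell,2\ell,4\ell,\dots\}\cap(0,d/4]$ such that every set $\ell j+R_jU_l$ contains some $Z_i$ with $i\in I_3$. In each set, select the observation of smallest index.

For a function $v$ of one observation, let $P_jv$ be the polynomial in $z$ that interpolates $v$ at these nodes. If there is no such radius, set $R_j=1$ and $P_jv=0$. Define
$$(Sv)(z)=\sum_j\beta(z/\ell-j)(P_jv)(z).$$

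The density of $Z$ is bounded above everywhere, and bounded below within distance $d/4$ of each $\ell j$. Thus $P(R_j>2^k\ell)\le C\exp(-c2^{kq})$ for the permitted radii. It follows that, for each fixed $a>0$,
$$E(R_j/\ell)^a\lesssim1.\tag{4}$$
Since $R_j\ge\ell$, every bounded $v$ also satisfies
$$\|Sv\|_\infty+\ell\|\nabla Sv\|_\infty\lesssim\|v\|_\infty.\tag{5}$$

**The update.** Let $\zeta(x)$ be the array $(\psi[E](x))_E$, where $E$ runs through the standard basis of $\mathbb R^{q\times(p-q)}$. With $\tilde v_i=v_i-(Sv)(Z_i)$, define the matrix
$$T(v)=\frac1{n^2}\sum_{i\in I_1,\,k\in I_2}K_h(Z_i-Z_k)\chi(X_i)\chi(X_k)\,\langle\zeta(X_i)-\zeta(X_k),\tilde v_i-\tilde v_k\rangle.$$
It is linear in $v$. Solve the linear system
$$T(D[\hat A])=T(V).$$
The new estimate is $\Pi(\hat A)$. If the system is singular, or if $\|\Pi(\hat A)-\Pi_0\|>2\tau$, return $\Pi_0$ instead. Every iterate therefore has error at most $3\tau$. Start at $\Pi_0$ and perform $J$ updates.

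### 2.3 Analysis

Put $\sigma=n^{-1}h^{-q/2}$, so that $\sigma\ge n^{-1/2}$. In the next lemma we condition on all earlier blocks.

**Lemma 2.** If $\eta$, and then $c_0$, are chosen small enough, the following hold.

1. $E|T(v)|\lesssim\|v\|_\infty$ for bounded functions $v$ of $X$.
2. $E|T(\varepsilon)|\lesssim\sigma$.
3. $E|T(g)|\lesssim\sigma+h^{s+t}+h^{1+2t}\ell^{s-1}$.
4. With probability $1-O(\sigma^2)$, we have $A\cdot T(D[A])\ge c|A|^2$ for all $A$.

*Proof.* Define
$$\mathcal E(F,G)=\iint K_h(z-z')(\chi f)(x)(\chi f)(x')\,\langle F(x)-F(x'),G(x)-G(x')\rangle\,dx\,dx'.$$
Given $I_3$, the statistic $T(v)$ is a two-sample U-statistic with mean $\mathcal E(\zeta,\bar v-Sv)$, where $\bar v(x)=E(v\mid X=x)$.

Its kernel is bounded by $C|K_h(Z-Z')|(\|\tilde v\|+\|\tilde v'\|)$, and $Z$ has a bounded density. So the kernel has second moment at most $Ch^{-q}E(\|\tilde v\|^2\mid I_3)$. By Cauchy–Schwarz, each first-order projection has second moment at most $CE(\|\tilde v\|^2\mid I_3)$. Hoeffding's decomposition gives
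$$E|T(v)-\mathcal E(\zeta,\bar v-Sv)|^2\lesssim(n^{-1}+n^{-2}h^{-q})E\|\tilde v\|^2\lesssim\sigma^2E\|\tilde v\|^2.\tag{6}$$

*Part 1.* This follows from the kernel bound and (5).

*Part 2.* The value $(S\varepsilon)(z)$ combines boundedly many errors, with bounded coefficients determined by the design. Hence $E\|\tilde\varepsilon\|^2\lesssim1$.

Each entry of $\mathcal E(\zeta,S\varepsilon)$ has the form $\sum_j\sum_i\langle c_{ji},\varepsilon_i\rangle$. Here $i$ runs over the nodes of $P_j$, and $c_{ji}$ is determined by the design and has norm $O(\ell^q)$.

If $j$ and $j'$ share a node, then $\ell|j-j'|\le2\max(R_j,R_{j'})$. There are at most $C\sum_j(R_j/\ell)^q$ such pairs. The errors are conditionally independent and centered, so (4) gives
$$E|\mathcal E(\zeta,S\varepsilon)|^2\lesssim\ell^{2q}\sum_jE(R_j/\ell)^q\lesssim n^{-1}.$$
Now apply (6).

*Part 3.* On $B^\top\Omega_d$ we have $g-Sg=\sum_jr_j$, where $r_j=\beta(\cdot/\ell-j)(g-P_jg)$.

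The operator $P_j$ reproduces the Taylor polynomial of $g$ at $\ell j$, and the Taylor remainder is $O(R_j^s)$ at the nodes. It follows that $r_j(\ell j+\ell\,\cdot)$ has $C^s$ norm $O(R_j^s)$. This also holds when $P_j=0$ and $R_j=1$.

The functions $a(z)=\int\chi f\zeta\,dw$ and $a'(z)=\int\chi f\,dw$ have bounded $C^t$ norms, and
$$\mathcal E(\zeta,r_j)=\iint K_h(z-z')\,\langle r_j(z)-r_j(z'),\ a(z)a'(z')-a'(z)a(z')\rangle\,dz\,dz'.$$
Lemma 1 bounds this by $C(R_j/\ell)^s\ell^q(h^{s+t}+h^{1+2t}\ell^{s-1})$. Sum over $j$ and use (4)–(6).

*Part 4.* Let $\mathcal E^0$ be the form $\mathcal E$ with $K^0$ in place of $K$. By (2) and (5),
$$\big|\mathcal E(\psi[A],D[A]-SD[A])-\mathcal E^0(\nabla m[A],\nabla m[A])\big|\le\{C(\eta+\tau)+C_Kc_0\}|A|^2,$$
where $C$ does not depend on $\eta\le1$.

We have $B^\top\nabla m(x)=\nabla g(z+A_*w)$. So for $|z-z'|\le h$, uniformly,
$$\nabla m[A](x)-\nabla m[A](x')=\sum_a\partial_am(x)\,(BA(w-w'))_a+o(|A|).$$
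The integrand of $\mathcal E^0(\nabla m[A],\nabla m[A])$ is nonnegative. Restrict it to $x\in\Omega_{3d}$ and $|w-w'|\le d/2$, where both cutoffs equal 1. Integrating over $x'$ gives
$$\mathcal E^0(\nabla m[A],\nabla m[A])\ge c\operatorname{tr}(A^\top B^\top\Pi BA)-o(|A|^2)\ge c'|A|^2,$$
with $c'$ independent of $\eta$ and $c_0$.

Choose $\eta$, and then $c_0$, so that the error above is at most $c'|A|^2/2$. Finally, apply (6) and Chebyshev's inequality to each of the finitely many matrices $T(D[E])$. ∎

**Proof of Theorems 1(a) and 2.** By (3),
$$T(D[\hat A-A_*])=T(g)+T(r_0)+T(\varepsilon).$$
On the event in Lemma 2(4), $|\hat A-A_*|$ is at most a constant times the norm of the right side. A reset cannot increase the error on this event, because it occurs only if $\|\Pi(\hat A)-\Pi\|>\tau$.

Let $\rho=\min(1/2,\rho_1,\rho_2)$ and $h=c_0n^{-2(1-\rho)/q}$. Then $h\le c_0\ell$ and $\sigma\asymp n^{-\rho}$. The inequality $\rho\le\rho_1$ gives $h^{s+t}\lesssim n^{-\rho}$, and $\rho\le\rho_2$ gives $h^{1+2t}\ell^{s-1}\lesssim n^{-\rho}$. Successive errors therefore satisfy
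$$E(e_{k+1}\mid\text{past})\le C\tau^{s_0-1}e_k+Cn^{-\rho}.$$
Choose $J$ so that $\tau^{(s_0-1)J}\le n^{-1/2}$. This proves Theorem 1(a).

For Theorem 2, take $N=2p+1$ and $h=c_0n^{-1/q}$, with $q$ estimated as in (2). The construction then depends only on $p$, $L$ and $s_0$. In the analysis, replace $s$ and $t$ by $\min(s,p)$ and $\min(t,p)$, which preserves $q\le2(s+t)$. ∎

## 3. The lower bounds

In this section $z=(x_1,\dots,x_q)$ and $w=x_p$. The response is a regression function of $X$ plus independent $N(0,1)$ noise. Let
$$G_0(z)=z_1+z_2^2+\dots+z_q^2.$$
We compare regression functions
$$(G_0+g)(z)\qquad\text{and}\qquad(G_0+g)(z+\delta we_1),\tag{7}$$
where $\|g\|_{C^s}\le C(p,s)$, $\|\nabla g\|_\infty\to0$ and $\delta\to0$. Their subspaces are at distance $\delta/\sqrt{1+\delta^2}$.

The components of $\nabla G_0$ are linearly independent functions. So, after cutting off the link outside $[-1,2]^q$, both models satisfy (A2)–(A3) for $V=Y$ and large $L$. They do so for $V=1\{Y\le\cdot\}$ as well, because $u\mapsto P(u+N(0,1)\le\cdot)$ is a smooth curve in $L^2(\gamma)$ with nonvanishing derivative.

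Suppose priors on the two types of model, with densities satisfying (A1), give sample mixtures at total variation distance at most $1/2$. Then Le Cam's inequality yields $\mathcal R_n\gtrsim\delta$.

The choice $f=1$, $g=0$, $\delta=n^{-1/2}$ has Kullback–Leibler divergence $1/6$. Hence $\mathcal R_n\gtrsim n^{-1/2}$ always, and it remains to treat $q>2(s+t)$. The idea is to hide the tilt by letting the design density oscillate in step with the link.

### 3.1 Local perturbations

Let $\ell\le n^{-1/q}$, $\delta\le\ell^s$ and $\mu=n\ell^q$. Fix $\varphi_0\in C_c^\infty((-3/2,3/2)^q)$, with values in $[0,1]$ and equal to 1 on $[-1,1]^q$. Put
$$\kappa=\frac{s-1}{\lceil t\rceil+1},\qquad N_1=\lceil q/\kappa\rceil,\qquad\varphi=\varphi_0^{N_1}.$$

Fix an integer $k_0\ge1$, and identify polynomials on $\mathbb R^q$ of degree less than $k_0$ with their coefficient vectors. Let $\mathbb A$ be a centered cube of such vectors, small enough that $\|\varphi a\|_{C^s}\le1$ for all $a\in2\mathbb A$. Let $\pi$ be the uniform law on $\mathbb A$. Constants below may depend on $k_0$.

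The *cells* are the nonempty sets $E_j=\{x\in\Omega:z/\ell-j\in(-2,2)^q\}$, for $j\in\mathbb Z^q$. For a given cell, put $v=z/\ell-j$ and $v'=v+(\delta/\ell)we_1$. With $\beta$ as in Section 2.2, define
$$u_a^0(x)=\ell^s\varphi(v)a(v),\qquad u_a^1(x)=\delta w\beta(v)+\ell^s\varphi(v')a(v').$$
Both vanish on $\Omega\setminus E_j$.

Choose $a_j\in\mathbb A$ for each cell. Then $G_0+\sum_ju^0_{a_j}$ and $G_0+\sum_ju^1_{a_j}$ are exactly the two functions in (7), with $g=\sum_j\ell^s(\varphi a_j)(\cdot/\ell-j)$. The bound on $\|g\|_{C^s}$ does not depend on $k_0$.

**Lemma 3.** There is a function $\Delta_a(x)$, affine in $a$ and zero for $v\notin\operatorname{supp}\varphi$, such that for $a\in\mathbb A$,
$$u_a^1=u_a^0+\ell^s\varphi(v)\Delta_a+O(1/n).$$
Its derivatives in $(v,w)$ of orders $0,\dots,\lceil t\rceil$ are $O(\delta\ell^{-s})$.

*Proof.* Put $b=\ell^\kappa$, so that $\delta/\ell\le b$. Let $\vartheta:\mathbb R\to[0,1]$ be smooth, zero on $(-\infty,1]$ and one on $[2,\infty)$. Set
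$$\Delta_a=\delta\ell^{-s}w\beta(v)+\vartheta\Big(\frac{\varphi_0(v)}b\Big)\Big[\Big(\frac{\varphi_0(v')}{\varphi_0(v)}\Big)^{N_1}a(v')-a(v)\Big].$$
On $\{\varphi_0\ge b\}$, the derivatives of order $r$ of $\varphi_0(v')/\varphi_0(v)-1$ are $O((\delta/\ell)b^{-r-1})$. By Leibniz's rule, the same bound holds for the second term of $\Delta_a$. For $r\le\lceil t\rceil$ this bound is $O(\delta\ell^{-s})$.

Since $\varphi\beta=\beta$, the error in the claimed identity is
$$\ell^s\{1-\vartheta(\varphi_0(v)/b)\}\{(\varphi a)(v')-(\varphi a)(v)\}.$$
Where it is nonzero, both $\varphi_0(v)$ and $\varphi_0(v')$ are $O(b)$. So it is $O(b^{N_1})=O(1/n)$. ∎

### 3.2 From one cell to the whole sample

Put $\kappa_0=4^{-q-1}$. A *local prior* is a law for a pair $(f_j,a_j)$, where $a_j\in\mathbb A$, $f_j=1$ off $E_j$, and $|f_j-1|\le\kappa_0$. Suppose each cell has two local priors, of types 0 and 1.

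Under hypothesis $i$, draw the pairs independently from the priors of type $i$. Use the regression function $G_0+\sum_ju^i_{a_j}$ and the design density proportional to $\prod_jf_j$. Each point lies in at most $4^q$ cells, so this product lies in $[1/2,2]$.

For $\mathbf x\in E_j^k$ and $\mathbf y\in\mathbb R^k$, define
$$\Gamma_a^i=\prod_{l=1}^k\exp\{u_a^i(x_l)y_l-u_a^i(x_l)^2/2\},\qquad W_k=E_0\big[f_j^{\otimes k}(\mathbf x)\Gamma^0_{a_j}\big]-E_1\big[f_j^{\otimes k}(\mathbf x)\Gamma^1_{a_j}\big].$$

**Lemma 4.** Suppose that, for every cell and every $k\ge1$,
$$|W_k|\le C^kb_k(\mathbf x)e^{C\|\mathbf y\|_1},\qquad\int_{E_j^k}b_k^2\le C^k\ell^{qk}d_k^2.$$
Then the two sample mixtures satisfy
$$\mathrm{TV}\le C'\Big\{n\sum_{k\ge1}\frac{(C'\mu)^{k-1}}{k!}d_k^2\Big\}^{1/2}+o(1).\tag{8}$$

*Proof.* Consider a Poisson sample whose design intensity is $4n\prod_jf_j$. It has at least $n$ points with probability $1-o(1)$. Selecting $n$ of them at random reproduces the original experiment. So it suffices to compare the Poisson mixtures.

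Color the cells by $j\bmod4$. Cells of the same color are disjoint. Change the priors and the functions $u^i$ from type 0 to type 1, one color at a time. There are $4^q$ steps, and the intermediate models need not belong to the class.

In one step, condition on the pairs of all other colors, whose law is the same on both sides. The Poisson processes in the cells being changed are then independent, and the remaining process has the same law on both sides. By convexity of total variation and subadditivity of squared Hellinger distance, it suffices to bound the Hellinger distance in one cell, uniformly in the conditioning.

Subtract the conditioned part of the regression function from $y$. Let
$$\nu(dx,dy)=4n\prod_{j'\ne j}f_{j'}(x)\,dx\,\gamma(dy)\quad\text{on }E_j\times\mathbb R.$$
Its mass satisfies $|\nu|\le C\mu\le C$. The intensity relative to $\nu$ is $\lambda=f_j\exp(uy-u^2/2)$, where $u=u^i_{a_j}$. At a configuration $o_1,\dots,o_k$, the density of mixture $i$ relative to $\mathrm{Poisson}(\nu)$ is
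$$p_i=E_i\Big[e^{|\nu|-\int\lambda\,d\nu}\prod_{l=1}^k\lambda(o_l)\Big]\ge c^{k+1}e^{-\|\mathbf y\|_1}.$$
Expand the exponential, with $W_0=0$, and apply Cauchy–Schwarz:
$$p_0-p_1=e^{|\nu|}\sum_{r\ge0}\frac{(-1)^r}{r!}\int W_{k+r}\,d\nu^r,\qquad(p_0-p_1)^2\le C\sum_{r\ge0}\frac1{r!}\int W_{k+r}^2\,d\nu^r.$$
Grouping terms by $k+r$, we bound the squared Hellinger distance by
$$\sum_{k\ge0}\frac1{k!}\int\frac{(p_0-p_1)^2}{p_0}\,d\nu^k\le\sum_{k\ge1}\frac{C^k}{k!}\int W_k^2e^{\|\mathbf y\|_1}\,d\nu^k\le\sum_{k\ge1}\frac{(C'\mu)^k}{k!}d_k^2.$$
There are $O(n/\mu)$ cells, which gives (8). ∎

We need one more identity. Let $\{Q_\alpha\}$ be an orthonormal basis, in $L^2(\pi)$, of the mean-zero polynomials in $a$ of degree at most $q$. Let $\tilde a$ be a random element of $2\mathbb A$, and put $c_\alpha=EQ_\alpha(\tilde a)$. Then for $k\le k_0$,
$$\int\Gamma_a^0\Big\{1+\sum_\alpha c_\alpha Q_\alpha(a)\Big\}\pi(da)=E\Gamma^0_{\tilde a}+O(n^{-1}e^{C\|\mathbf y\|_1}).\tag{9}$$
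Indeed, the identity is exact for polynomials of degree at most $q$. On $2\mathbb A$, the remainder of the degree-$q$ Taylor expansion of $a\mapsto\Gamma_a^0$ is $O(\ell^{s(q+1)}e^{C\|\mathbf y\|_1})$.

### 3.3 Proof of Theorem 1(b)

If $t=0$ and $q>2s$, then $\rho_2<\rho_1$, so (b) follows from (c). Assume $t>0$. Take
$$k_0=1,\qquad\ell=c\,n^{-2/(q+2s+2t)},\qquad\delta=\ell^{s+t}.$$
Then $\ell\le n^{-1/q}$, and $a$ is a scalar. For $a\sim\pi$ put $\tilde a(x)=a+\Delta_a(x)$, which lies in $2\mathbb A$. Define
$$c_\alpha(x)=EQ_\alpha(\tilde a(x)),\qquad f^{(a)}(x)=1+\sum_\alpha c_\alpha(x)Q_\alpha(a).$$

Since $EQ_\alpha(a)=0$, Lemma 3 shows that $c_\alpha$ vanishes for $v\notin\operatorname{supp}\varphi$. It also shows that the $x$-derivatives of $c_\alpha$ of order $r\le\lceil t\rceil$ are $O(\ell^{t-r})$. Thus $|f^{(a)}-1|\lesssim\ell^t$, and the product of such functions over all cells has bounded $C^t$ norm. So (A1) holds.

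Let $a,a'$ be independent with law $\pi$. The type 0 prior is the law of $(f^{(a)},a)$, and the type 1 prior is the law of $(f^{(a')},a)$.

For $k=1$, we have $Ef^{(a')}(x)=1$ and $u^0_{\tilde a(x)}(x)=u_a^1(x)+O(1/n)$. By (9), we may take $d_1=1/n$.

For $k\ge2$, write $F_a=\prod_lf^{(a)}(x_l)$. Then
$$W_k=\operatorname{Cov}(F_a,\Gamma_a^0)+EF_a\cdot E(\Gamma_a^0-\Gamma_a^1).$$
Up to factors $C^ke^{C\|\mathbf y\|_1}$, the quantities $F_a-1$, $\Gamma_a^0-1$ and $\Gamma_a^0-\Gamma_a^1$ are bounded by $\ell^t$, $\ell^s$ and $\delta$ respectively. So we may take $d_k=\delta$.

The expression in braces in (8) is therefore
$$O(n^{-1}+n^2\ell^q\delta^2)=O(n^{-1}+c^{q+2s+2t}).$$
For small $c$, the total variation distance is at most $1/2$. Hence $\mathcal R_n\gtrsim\delta\asymp n^{-\rho_1}$. ∎

### 3.4 Proof of Theorem 1(c)

Let $t=0$ and $q>2s$. Fix any $k_0\ge2$, and put
$$\ell=n^{-(1+2/k_0)/q},\qquad\theta=n^{-\frac{q-2s}{q(q+2)}},\qquad\delta=\frac{\theta\ell^s}{(\log n)^{k_0+1}}.\tag{10}$$
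Then $\mu=n^{-2/k_0}$. We will match configurations of up to $k_0$ observations in a cell, outside a set of relative volume about $\theta^q$.

**Step 1: prescribing moments of the density.** Let $\mathcal T_k$ be the space of functions on $E_j^k$ of the form
$$F=\sum_{r\ge1}\lambda_r\,h_{r1}\otimes\dots\otimes h_{rk},\qquad|h_{rl}|\le1,\quad\sum_r|\lambda_r|<\infty,$$
with measurable real factors. Its norm is the infimum of $\sum_r|\lambda_r|$ over all such representations. This norm dominates the sup norm and is submultiplicative under pointwise products.

**Lemma 5.** Let $F_k\in\mathcal T_k$ be symmetric, for $1\le k\le k_0$. There is a countably supported signed measure $\sigma$ on functions $f:E_j\to[1-\kappa_0,1+\kappa_0]$ such that
$$\int d\sigma=0,\qquad\int f^{\otimes k}\,d\sigma=F_k\quad(1\le k\le k_0),\qquad\|\sigma\|\le C\sum_k\|F_k\|_{\mathcal T_k}.$$
Here $\|\sigma\|$ is the total variation norm.

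*Proof.* By polarization, the symmetrization of $h_1\otimes\dots\otimes h_k$ equals
$$\frac1{2^kk!}\sum_{\epsilon\in\{\pm1\}^k}\epsilon_1\cdots\epsilon_k\Big(\sum_l\epsilon_lh_l\Big)^{\otimes k}.$$
By linearity, it therefore suffices to produce the moment $h^{\otimes k}$ at order $k$, where $|h|\le1$, and zero at the other orders in $\{0,\dots,k_0\}$.

Take $f=\xi+\xi'h$, where $(\xi,\xi')$ ranges over a fixed $(k_0+1)\times(k_0+1)$ grid with $|\xi-1|,|\xi'|\le\kappa_0/2$. Vandermonde inversion gives signed weights on the grid under which $\xi^i(\xi')^{i'}$ has integral $1\{i=0,\,i'=k\}$, for $0\le i,i'\le k_0$. Expanding the tensor powers of $f$ proves the claim. ∎

**Step 2: truncated interpolation.** Let $\varrho$ be a smooth, radially nonincreasing function on $\mathbb R^q$, equal to 1 for $|u|\le4\sqrt q$ and to 0 for $|u|\ge8\sqrt q$. For integers $r\ge0$, put
$$\varrho_r(u)=\varrho(2^ru)-\varrho(2^{r+1}u),\qquad H_r(u)=\varrho_r(u)\frac u{|u|^2}=2^rH_0(2^ru).$$
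Then $\varrho_r\ge0$, and $\sum_r\varrho_r(u)=1$ for $0<|u|\le4\sqrt q$.

Let $k\le k_0$, and let $\mathbf x\in E_j^k$ have rescaled coordinates $v_1,\dots,v_k$. Define polynomials in $v$ of degree at most $k-1$ by
$$\mathsf L_i(v)=\sum_{(r_l)_{l\ne i}:\ 2^{\sum r_l}\le1/\theta}\ \prod_{l\ne i}(v-v_l)\cdot H_{r_l}(v_i-v_l).$$
For $k=1$ this means $\mathsf L_1=1$. These polynomials have three properties.

(i) $\mathsf L_i(v_l)=0$ for $l\ne i$, and $0\le\mathsf L_i(v_i)\le1$.

(ii) The set $\mathcal B_k$ on which some $\mathsf L_i(v_i)\ne1$ has volume $O(\ell^{qk}\theta^q(\log n)^{k_0})$.

Indeed, at almost every point of $\mathcal B_k$ there are an index $i$ and an omitted multi-index $(r_l)$ with $|v_i-v_l|\le C2^{-r_l}$ for all $l\ne i$. These constraints define a set of volume $O(\ell^{qk}2^{-q\sum r_l})$. Sum over the omitted multi-indices.

(iii) As functions of $\mathbf x$, the coefficients of $\mathsf L_i$ have $\mathcal T_k$ norm $O(\theta^{-1}(\log n)^{k_0})$.

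Indeed, $H_0\in C_c^\infty$. On a fixed large torus, the Fourier coefficients of $H_r$ are therefore $O(2^{r-rq}(1+2^{-r}|\xi|)^{-q-1})$, and their absolute sum is $O(2^r)$. Separating variables in the Fourier series shows that each component of $H_r(v_i-v_l)$ has norm $O(2^r)$. So each of the $O((\log n)^{k_0})$ products has coefficients of norm $O(1/\theta)$.

Now define the polynomial
$$\tilde a=a+\sum_{i=1}^k\Delta_a(x_i)\,\mathsf L_i.$$
By Lemma 3 and (i),
$$|u^0_{\tilde a}(x_l)-u^1_a(x_l)|\lesssim n^{-1}+\delta\,1_{\mathcal B_k}(\mathbf x)\qquad(l\le k).\tag{11}$$
By (iii) and (10), $\tilde a-a$ is affine in $a$, with coefficients of $\mathcal T_k$ norm $O(1/\log n)$. In particular, $\tilde a\in2\mathbb A$.

The functions
$$c_{\alpha,k}(\mathbf x)=\int Q_\alpha(\tilde a)\,\pi(da)=\int\{Q_\alpha(\tilde a)-Q_\alpha(a)\}\,\pi(da)$$
are symmetric in $x_1,\dots,x_k$. Since $Q_\alpha$ is a fixed polynomial, submultiplicativity gives
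$$\|c_{\alpha,k}\|_{\mathcal T_k}=O(1/\log n).\tag{12}$$

**Step 3: the priors.** Let $Q_*=\max_\alpha\sup_{\mathbb A}|Q_\alpha|$, and let $\Lambda_0$ be the unit mass at $f\equiv1$. Given a finite, countably supported positive measure $\Lambda_r$, use Lemma 5 to choose signed measures $\sigma_{\alpha,r}$ of mass zero with
$$\int f^{\otimes k}\,d\sigma_{\alpha,r}=c_{\alpha,k}\int f^{\otimes k}\,d\Lambda_r\qquad(1\le k\le k_0).$$
Set $\Lambda_{r+1}=Q_*\sum_\alpha|\sigma_{\alpha,r}|$.

The integral on the right has $\mathcal T_k$ norm at most $2^k\|\Lambda_r\|$. So (12) gives $\|\Lambda_{r+1}\|\le\|\Lambda_r\|/2$ for large $n$. The sums $\Lambda=\sum_r\Lambda_r$ and $\sigma_\alpha=\sum_r\sigma_{\alpha,r}$ therefore converge, and
$$Q_*\sum_\alpha|\sigma_\alpha|\le\Lambda,\qquad\int f^{\otimes k}\,d\sigma_\alpha=c_{\alpha,k}\int f^{\otimes k}\,d\Lambda.\tag{13}$$

Define the local priors of types 0 and 1 to be, respectively,
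$$\frac{\pi(da)\{\Lambda(df)+\sum_\alpha Q_\alpha(a)\sigma_\alpha(df)\}}{\|\Lambda\|}\qquad\text{and}\qquad\frac{\pi(da)\Lambda(df)}{\|\Lambda\|}.$$
By (13), both are probability measures. The resulting design densities lie in $[1/4,4]$. So the models belong to the class for a value of $L$ that does not depend on $k_0$.

**Step 4: comparison.** For $k\le k_0$, (13) and (9) give
$$W_k=\frac{\int f^{\otimes k}\,d\Lambda}{\|\Lambda\|}\int(\Gamma^0_{\tilde a}-\Gamma^1_a)\,\pi(da)+O(n^{-1}e^{C\|\mathbf y\|_1}).$$
By (11) and (ii), Lemma 4 applies with
$$d_k^2=n^{-2}+\delta^2\theta^q(\log n)^{k_0}\qquad(k\le k_0).$$
For $k>k_0$ we use the trivial bound $d_k=1$. The expression in braces in (8) is then at most a constant times
$$n^{-1}+n\delta^2\theta^q(\log n)^{k_0}+n\mu^{k_0}.$$
The last term equals $1/n$. Since $n\theta^{q+2}\ell^{2s}\le1$, the middle term is at most $(\log n)^{-k_0-2}$. So the total variation distance tends to zero, and
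$$\mathcal R_n\gtrsim\delta=n^{-\frac{s+1}{q+2}-\frac{2s}{qk_0}}(\log n)^{-k_0-1}.$$
As $k_0$ is arbitrary, Theorem 1(c) follows. ∎
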